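\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\def\mm{\mathfrak m}\def\nn{\mathfrak n}\def\pp{\mathfrak p}
\def\uu{\mathfrak u}\def\tf{\mathfrak t}
\def\PP{\mathbb P}\def\ZZ{\mathbb Z}\def\NN{\mathbb N}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cI{\mathcal I}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cT{\mathcal T}\def\cV{\mathcal V}

\title[Instability of associated primes]{Instability of associated primes in the cohomology of powers of ideals}
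\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the cohomology of the symmetric powers of any vector bundle on any projective scheme is the local cohomology of the powers of a homogeneous ideal $I$ in a polynomial ring $R$. As a consequence, the set $\bigcup_n\Ass\Ext^j_R(R/I^n,R)$ can be infinite, and the length of $H^l_\mm(R/I^n)$ can be finite but larger than $n^{c\dim R}$ for any given $c$. The same construction gives local cohomology modules with infinitely many minimal primes.
\end{abstract}

\maketitle

\section*{Introduction}

Let $I$ be a homogeneous ideal of a polynomial ring $R$ in $r$ variables over a field $K$, and let $\mm$ be the maximal homogeneous ideal. By a theorem of M. Brodmann \cite{B}, the set $\Ass(R/I^n)$ is constant for large $n$. When $I$ is generated by $s$ monomials of degree at most $d$, L. T. Hoa \cite{H} bounded the place where this happens in terms of $r,s,d$, by controlling the vanishing of $H^0_\mm(I^n/I^{n+1})$. His bound was recently lowered to order $d^{r-1}$ by T. N. Trung \cite{T}.

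A prime of height $j$ is associated to $R/I^n$ exactly when it lies in the support of $\Ext^j_R(R/I^n,R)$. So these theorems describe only some of the associated primes of the Ext modules, and at $\mm$ they concern only the zeroth local cohomology. For monomial ideals the higher local cohomology is also well behaved (see \cite{HT}, \cite{DM1}). For other ideals there are three questions which, as far as I know, have been open.

\smallskip
(1) {\it Is the set $\bigcup_n\Ass\Ext^j_R(R/I^n,R)$ finite?} L. Melkersson and P. Schenzel \cite{MS} extended Brodmann's theorem to Tor and asked about $\Ext^j(R/I^n,M)$ over any Noetherian ring. In that generality the answer is negative, since A. K. Singh \cite{Si} and M. Katzman \cite{Ka} found singular rings for which the direct limit $H^j_I(M)$ has infinitely many associated primes. This cannot happen when $M=R$ is a polynomial ring \cite{HS}, \cite{L}.

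(2) {\it For a finitely generated module $M$ over a Noetherian ring, does $H^j_I(M)$ have only finitely many minimal primes?} Equivalently, is its support closed? This is what remains of C. Huneke's problem \cite{Hu} on associated primes after \cite{Si} and \cite{Ka}. The answer is positive in cohomological dimension at most two, for local rings of dimension at most four \cite{HKM}, and for hypersurface rings in positive characteristic \cite{HN}, \cite{KZ}.

(3) {\it If the modules $H^l_\mm(R/I^n)$ have finite length, are their degrees bounded below linearly in $n$, and is their length $O(n^r)$?} H. Dao and J. Monta\~no \cite{DM1}, \cite{DM2} proved that the first property implies the second, and that a polynomial lower bound for the degrees always exists. Linear bounds are known under complete intersection hypotheses \cite{DM2}, \cite{BBLSZ}.

\smallskip
In this paper all three questions are answered in the negative. The reason is that, apart from $H^0_\mm$, the local cohomology of powers is as general as sheaf cohomology. Given a coherent sheaf $\cG$ and a vector bundle $\cE$ on a projective scheme $X$, we construct $R$, $I$ and a number $q$ with
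$$H^{q+i}_\mm(R/I^n)\cong H^i(X,\cG\otimes\Sym^n\cE)\qquad\text{for all } n\ge1,\ 0\le i\le\dim X.$$
No positivity of $\cE$ is assumed, and no other summand appears. The main result, Theorem \ref{main}, is a graded version of this. Applied to products of elliptic curves, the construction settles (1) and (2) (Theorem \ref{primes}). It also settles (3), with length above $n^{cr}$ for any given $c$ (Theorem \ref{growth}). In characteristic zero the length of $H^l_\mm(R/I^n)$ can count the solutions of an arbitrary Diophantine equation (Theorem \ref{dioph}). In particular, no bound in terms of $r,s,d$, as in \cite{H}, holds for higher local cohomology.

The closest earlier constructions are those of \cite{CH} and \cite{CCHS}. There, line bundles on abelian varieties give singular graded rings in which the vanishing of local cohomology is not eventually constant. From these papers I take the idea of reading the cohomology of line bundles off a bigraded module. Placing a given module between two powers of an ideal of variables is a device of B. Ullery \cite{U}, and monomial ideals with gaps were used for depth functions in \cite{HH}. Prescribing the local cohomology of a single ideal goes back to \cite{EG}. Superlinear growth for {\it symbolic} powers was recently obtained from pencils of cubics in \cite{Sy}.

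There are three sections. Section 1 contains two preparatory lemmas. One puts a graded family of modules into the rings $R/I^n$, and the other isolates a single twist of a sheaf in a range of cohomological degrees. Section 2 proves the main theorem, and Section 3 draws the consequences. The ideals of the main theorem are not radical and need many variables. We therefore end with two examples, which show that (1) fails for a prime ideal in four variables and that (2) fails for a normal domain.

\section{Summands of powers and isolated twists}

Let $S$ be a standard graded polynomial ring over $K$ with maximal homogeneous ideal $\nn$. Put
$$R=S[T_1,\dots,T_p,e_1,\dots,e_g],\qquad p,g\ge1,$$
where all variables have degree one. We view $\bigoplus_iS[T]e_i\subset R$ as a free $S[T]$-module. Let $U$ be a submodule generated by elements which are homogeneous both in total degree and in $T$, and whose $T$-degree is at most one. Put $N=(\bigoplus_iS[T]e_i)/U$, and write $N_\nu$, $U_\nu$ for the parts of $T$-degree $\nu$.

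\begin{Lemma}\label{slab}
Let $I=(T)^3+(e)^2(T,e)+U_2R$. For every $n\ge1$, the module $N_{3n-1}$ is a submodule of $R/I^n$ annihilated by $(T,e)$, and the inclusion induces isomorphisms
$$H^l_\nn(N_{3n-1})\cong H^l_\mm(R/I^n)\qquad (l<\dim S).$$
\end{Lemma}

\begin{proof}
In this proof, degree means degree in $T$ and $e$ together. The ideal $I$ is homogeneous in $T$ and in $e$, and it is generated in degree $3$. It contains every monomial of degree $3$ whose $e$-degree is not $1$.

Every integer between $2$ and $3n$ is a sum of at most $n$ terms equal to $2$ or $3$. Hence $I^n$ contains every monomial of degree $3n$ whose $e$-degree is not $1$. Every monomial of degree $3n+1$ has such a divisor: remove the factor $e_i$ if the $e$-degree is $1$, a factor $T_i$ if it is $2$, and any factor otherwise. Thus $(T,e)^{3n+1}\subseteq I^n$.

A product of $n$ generators of $I$ has $e$-degree $1$ only if one factor comes from $U_2$ and the others come from $(T)^3$. So the part of $I^n$ of degree $3n$ and $e$-degree $1$ is $S[T]_{3n-3}U_2=U_{3n-1}$. As an $S$-module, we therefore have
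$$R/I^n=N_{3n-1}\oplus\bigoplus_{j<3n}S[T,e]_j.$$
The second summand is free, so its local cohomology vanishes below $\dim S$. Finally, $\mm$ and $\nn$ generate ideals of $R/I^n$ with the same radical.
\end{proof}

For an integer $\beta\ge1$ put
$$\Pi=\PP^{2\beta}\times\PP^{6\beta},\qquad
\Omega=\Omega^{\beta}_{\PP^{2\beta}}\boxtimes\Omega^{3\beta}_{\PP^{6\beta}}.$$

\begin{Lemma}\label{window}
Let $\cG$ be a coherent sheaf on a projective $K$-scheme $X$ with $\dim X<\beta$. For $0\le i\le\dim X$ we have
$$H^{4\beta+i}\bigl(X\times\Pi,\ \cG\boxtimes\Omega(k_1,k_2)\bigr)\cong
\begin{cases}H^i(X,\cG)&\text{if } k_1=k_2=0,\\ 0&\text{otherwise.}\end{cases}$$
\end{Lemma}

\begin{proof}
We use Bott's formula, which holds in every characteristic. For $0<b<a$, the sheaf $\Omega^b_{\PP^a}(k)$ has cohomology only in the degrees $0$, $b$ and $a$. Its $b$-th cohomology is $K$ for $k=0$, and zero for $k\neq0$.

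By the K\"unneth formula, $\Omega(k_1,k_2)$ has cohomology only in the degrees $l_1+l_2$ with $l_1\in\{0,\beta,2\beta\}$ and $l_2\in\{0,3\beta,6\beta\}$. These are multiples of $\beta$, and $l_1+l_2=4\beta$ forces $(l_1,l_2)=(\beta,3\beta)$. Since $\dim X<\beta$, a second application of the K\"unneth formula gives the claim.
\end{proof}

\section{Local cohomology of $R/I^n$}

Throughout this section we fix:
\begin{itemize}
\item a projective $K$-scheme $X$ and a coherent sheaf $\cG\ne0$ on $X$;
\item a vector bundle $\cE$ of positive rank on $X$;
\item a line bundle $\cF$ generated by global sections $\sigma_1,\dots,\sigma_m$, where $m\ge1$;
\item an integer $w\ge0$.
\end{itemize}
For $\gamma=(\gamma_1,\dots,\gamma_w)$ we write $|\gamma|=\gamma_1+\dots+\gamma_w$. If $w=0$, the set $\ZZ_{>0}^w$ has one element, with $|\gamma|=0$, and $\cF$ plays no role.

Choose $\beta>\max\{\dim X,m\}$ and a very ample line bundle $\cA$ on $X$. Embed $Z=X\times\Pi$ by $\cB=\cA\boxtimes\cO(1,1)$ in the projective space with coordinate ring $K[u]=K[u_0,\dots,u_\rho]$. Note that $\rho\ge8\beta$. On $Z$ consider the sheaves
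$$\cM=\cG\boxtimes\Omega(-1,0),\qquad
\cV=\bigl(\cE\boxtimes\cO(2,0)\bigr)\oplus\bigl(\cO_X\boxtimes\cO(-1,0)\bigr).$$
The pull-back of $\cF$ to $Z$ is again denoted by $\cF$.

\begin{Lemma}\label{select}
Let $\nu\ge0$, $j,k\in\ZZ$ and $0\le i\le\dim X$. If $k=0$ and $\nu=3n-1$ for an integer $n$, then
$$H^{4\beta+i}(Z,\cM\otimes\Sym^\nu\cV\otimes\cF^j\otimes\cB^k)\cong H^i(X,\cG\otimes\Sym^n\cE\otimes\cF^j).$$
In all other cases the left hand side is zero.
\end{Lemma}

\begin{proof}
The sheaf on the left is
$$\bigoplus_{n=0}^{\nu}\ (\cG\otimes\Sym^n\cE\otimes\cF^j\otimes\cA^k)\boxtimes\Omega(3n-\nu-1+k,\ k).$$
Now apply Lemma \ref{window}.
\end{proof}

We next turn these sheaves into a module of the kind considered in Lemma \ref{slab}. Choose finitely generated graded $K[u]$-modules $M$ and $V$ with associated sheaves $\cM$ and $\cV$. After truncation, we may assume that $M$ has generators $e_1,\dots,e_g$ of one degree $d_M$, and that $V$ has generators $T_1,\dots,T_p$ of one degree $d_V$. These choices do not involve $w$.

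Let $S=K[u,t]$, where $t=(t_{ab})$ is an $m\times w$ matrix of variables. Put $\uu=(u)$, $\tf=(t)$ and $\nn=\uu+\tf$. Let $Q$ be the image of the homomorphism of $K[u]$-algebras
$$S\longrightarrow\bigoplus_{k,j\ge0}H^0(Z,\cB^k\otimes\cF^j)\otimes_KK[y_1,\dots,y_w]_j,
\qquad t_{ab}\mapsto\sigma_a\otimes y_b.$$
Since the $\sigma_a$ generate $\cF$, the sheaf associated to $Q$, with respect to the grading by $k$, is $\Sym(\cF^{\oplus w})$. Define
$$N=M\otimes_{K[u]}\Sym_{K[u]}(V)\otimes_{K[u]}Q.$$

This is an $S[T]$-module generated by $e_1,\dots,e_g$. The relations coming from $M$ and $Q$ have $T$-degree $0$, and those coming from $V$ have $T$-degree $1$. All of them can be chosen homogeneous in $u$, in $t$ and in $T$. Hence Lemma \ref{slab} applies to $N$.

The module $N$ has three gradings: its degree $k$ as a tensor product of graded $K[u]$-modules, the $t$-degree $j$, and the $T$-degree $\nu$. The total degree used in Lemma \ref{slab} is
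\begin{equation}\label{degree}
(k-d_M-d_V\nu)+j+\nu+1 .
\end{equation}
The sheaf associated to $N_\nu$ is $\cM\otimes\Sym^\nu\cV\otimes\Sym(\cF^{\oplus w})$.

\begin{Proposition}\label{coh}
Let $0\le i\le\dim X$.

{\rm (i)} If $w=1$, then $H^{4\beta+1+i}_\uu(N)$ is annihilated by $(u,T)$, and as a $K[t]$-module
$$H^{4\beta+1+i}_\uu(N)\cong\bigoplus_{n\ge1}\ \bigoplus_{j\ge0}H^i(X,\cG\otimes\Sym^n\cE\otimes\cF^j),$$
where $t_{a1}$ acts as multiplication by $\sigma_a$.

{\rm (ii)} For all $w\ge0$ and $n\ge1$,
$$H^{4\beta+w+1+i}_\nn(N_{3n-1})\cong\bigoplus_{\gamma\in\ZZ_{>0}^w}H^i(X,\cG\otimes\Sym^n\cE\otimes\cF^{-|\gamma|}),$$
and the summand $\gamma$ lies in the degrees $k=0$, $j=-|\gamma|$.
\end{Proposition}

\begin{proof}
(i) For $l\ge1$ we have
$$H^{l+1}_\uu(N_\nu)\cong\bigoplus_{k\in\ZZ}\bigoplus_{j\ge0}H^l(Z,\cM\otimes\Sym^\nu\cV\otimes\cF^j\otimes\cB^k).$$
Taking $l=4\beta+i$ and using Lemma \ref{select} gives the isomorphism. Only degrees with $k=0$ and $\nu\equiv-1\pmod3$ occur. Therefore $u$ and $T$ act as zero.

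(ii) The module $N$ is annihilated by the $2\times2$ minors of $t$. For $w\geq1$ these minors define a quotient of $K[t]$ of dimension $m+w-1$. By Grothendieck's vanishing theorem,
\begin{equation}\label{van}
H^l_\tf(N_\nu)=0\qquad\text{for } l\ge m+w.
\end{equation}
This is also true for $w=0$.

On an open subset of $Z$ where $\cF$ has a generator $\theta$, the algebra $\Sym(\cF^{\oplus w})$ is the polynomial ring in $\theta y_1,\dots,\theta y_w$, and $\tf$ generates the ideal of these variables. So the sheaf associated to $H^l_\tf(N_\nu)$ vanishes for $l\neq w$. For $l=w$, the usual basis of inverse monomials identifies it with
$$\bigoplus_{\gamma\in\ZZ_{>0}^w}\cM\otimes\Sym^\nu\cV\otimes\cF^{-|\gamma|}.$$

Let $\check C$ be the \v Cech complex of the covering of the complement of $V(\uu)$ by the open sets $u_a\ne0$. There is an exact triangle
$${\bf R}\Gamma_\nn(N_\nu)\to{\bf R}\Gamma_\tf(N_\nu)\to\check C\otimes{\bf R}\Gamma_\tf(N_\nu)\to{}.$$
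For $l>m+w$, this triangle and (\ref{van}) give
\begin{align*}
H^l_\nn(N_\nu)&\cong H^{l-1}\bigl(\check C\otimes{\bf R}\Gamma_\tf(N_\nu)\bigr)\\
&\cong\bigoplus_{k\in\ZZ}\bigoplus_{\gamma}H^{l-1-w}(Z,\cM\otimes\Sym^\nu\cV\otimes\cF^{-|\gamma|}\otimes\cB^k).
\end{align*}
Take $l=4\beta+w+1+i$ and $\nu=3n-1$, and apply Lemma \ref{select}.
\end{proof}

We can now prove the main result.

\begin{Theorem}\label{main}
There are a polynomial ring $R$ over $K$, a homogeneous ideal $I\subset R$ and an integer $q$ such that, for all $n\ge1$ and $0\le i\le\dim X$,
$$H^{q+i}_\mm(R/I^n)\cong\bigoplus_{\gamma\in\ZZ_{>0}^w}H^i(X,\cG\otimes\Sym^n\cE\otimes\cF^{-|\gamma|}).$$
Moreover:

{\rm (i)} $\dim R=mw+r_0$, where $r_0$ does not depend on $w$.

{\rm (ii)} The summand $\gamma$ lies in degree $an+b-|\gamma|$, for some constants $a,b$.

{\rm (iii)} If $w=1$, then $m$ of the variables of $R$ act on the right hand side as multiplication by $\sigma_1,\dots,\sigma_m$, and the other variables act as zero.
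\end{Theorem}

\begin{proof}
Let $R=S[T,e]$, let $I$ be the ideal attached to $N$ by Lemma \ref{slab}, and put $q=4\beta+w+1$. We have
$$q+i<8\beta+1+w\le\rho+1+mw=\dim S.$$
So the isomorphism follows from Lemma \ref{slab} and Proposition \ref{coh}(ii).

Statement (i) holds with $r_0=\rho+1+p+g$, and (ii) follows from (\ref{degree}). For (iii), the variables $T,e$ annihilate $N_{3n-1}$, and $u$ acts as zero because only the degree $k=0$ occurs. The identifications in the proof of Proposition \ref{coh}(ii) are $K[t]$-linear.
\end{proof}

\section{Instability of associated primes}

From now on $K$ is algebraically closed. Let $C$ be an elliptic curve with origin $o$, and let $\varphi:C\to\PP^1$ be given by two sections generating $\cO_C(2o)$. The set of points $x\in C$ with $nx=o$ is denoted by $C[n]$. If $\mu$ is the addition of $C$, the Poincar\'e bundle on $C\times C$ is
$$\cP=\mu^*\cO(o)\otimes{\rm pr}_1^*\cO(-o)\otimes{\rm pr}_2^*\cO(-o).$$

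\begin{Theorem}\label{primes}
{\rm (i)} There are a finitely generated graded module $N$ over a polynomial ring $D$, an ideal $\uu$ generated by variables and an integer $l$ such that $\Supp H^l_\uu(N)$ is the union of countably infinitely many lines through the origin. These lines give infinitely many minimal primes, so the support is not closed. This remains true after localizing at the origin, and after replacing $N$ by the idealization $D\ltimes N$.

{\rm (ii)} There are a homogeneous ideal $I$ of a polynomial ring $R$, an integer $j$ and distinct primes $\pp_x$, $x\in\PP^1(K)$, such that for all $n\ge1$
$$\Ass\Ext^j_R(R/I^n,R)=\{\pp_x\mid x\in\varphi(C[n])\}.$$
In particular, the union of these sets is infinite.
\end{Theorem}

\begin{proof}
Take $X=C\times C$, $\cG=\cO_X$, $\cE=\cP$, $\cF={\rm pr}_1^*\cO(2o)$, $m=2$ and $w=1$.

The restriction of $\cP^n$ to $\{x\}\times C$ has degree zero, and it is trivial exactly when $x\in C[n]$. Hence ${\rm pr}_{1*}\cP^n=0$, and by base change $R^1{\rm pr}_{1*}\cP^n$ has support $C[n]$. The sheaf $\cT_n=\varphi_*R^1{\rm pr}_{1*}\cP^n$ on $\PP^1$ thus has the finite support $\varphi(C[n])$. The Leray spectral sequence gives
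$$H^1(X,\cP^n\otimes\cF^j)\cong H^0(\PP^1,\cT_n(j))\qquad(j\in\ZZ).$$
Note that $\bigcup_n\varphi(C[n])$ is infinite in every characteristic.

(i) Let $D=S[T]$ and $l=4\beta+2$. By Proposition \ref{coh}(i), the module $H^l_\uu(N)$ is annihilated by $(u,T)$. As a module over the polynomial ring $K[t]$ in two variables, it is
$$\bigoplus_{n\ge1}\bigoplus_{j\ge0}H^0(\PP^1,\cT_n(j)).$$
Its support is the union of the lines over the points of $\bigcup_n\varphi(C[n])$. For the idealization, note that $H^l_\uu(D)=0$ because $l<\rho+1$.

(ii) By Theorem \ref{main},
$$H^{q+1}_\mm(R/I^n)\cong\bigoplus_{j<0}H^0(\PP^1,\cT_n(j)),$$
and all variables other than $t$ act as zero. By local duality, the graded dual of this module is $\Ext_R^{\dim R-q-1}(R/I^n,R)$, up to a shift. Its support is the union of the lines over $\varphi(C[n])$. A linear form in $t$ without zeros on $\varphi(C[n])$ acts surjectively on the local cohomology module, and so injectively on its dual. Hence $\mm$ is not an associated prime of the dual. It remains to let $\pp_x$ be the ideal of the line over $x$.
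\end{proof}

For question (3) we need line bundles on $C^h$. To a symmetric integer matrix $P=(p_{ab})$ of size $h$ we attach
$$\cL(P)=\bigotimes_a{\rm pr}_a^*\cO(o)^{p_{aa}}\otimes\bigotimes_{a<b}{\rm pr}_{ab}^*\cP^{p_{ab}}.$$
Then $\cL(P+P')=\cL(P)\otimes\cL(P')$, and under the product polarization $\cL(P)$ corresponds to the endomorphism $P$ of $C^h$. We use the Riemann--Roch and index theorems for abelian varieties (\cite{Mu}, Section 16) in the following form. We have $\chi(\cL(P))=\det P$. If $\det P\ne0$, then $\cL(P)$ has exactly one non-zero cohomology group, and its degree is the number of negative eigenvalues of $P$.

\begin{Theorem}\label{growth}
For every integer $c\ge1$ there are a homogeneous ideal $I$ of a polynomial ring $R$ and an integer $l$ with the following properties. The module $H^l_\mm(R/I^n)$ has finite length for all $n\ge1$. For all large $n$ its length is at least $n^{c\dim R}$, and it is non-zero in some degree below $-n^c$.
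\end{Theorem}

\begin{proof}
Put $\delta=3c+1$. Let $P_n$ be the symmetric matrix of size $\delta+1$ whose $(a,b)$ entry is $-1$ if $a+b=\delta+2$, is $n$ if $a+b=\delta+3$, and is $0$ otherwise. Its determinant is $\pm1$ for every real $n$. So the number $\iota$ of its negative eigenvalues does not depend on $n$.

Let $v=(1,0,\dots,0)^T$. The equation $P_nx=v$ says that $x_{\delta+1}=-1$ and $x_a=nx_{a+1}$ for $a\le\delta$. Hence $v^TP_n^{-1}v=-n^\delta$. It follows that
$$P(n,j)=\begin{pmatrix}-2j&v^T\\ v&P_n\end{pmatrix}
\quad\text{is congruent to}\quad
\begin{pmatrix}n^\delta-2j&0\\ 0&P_n\end{pmatrix}.$$

Take $X=C^{\delta+2}$, $\cF={\rm pr}_1^*\cO(2o)$ with $m=2$, and
$$\cG=\cL(P(0,0)),\qquad\cE=\cL(P(1,0)-P(0,0)).$$
Then $\cG\otimes\cE^n\otimes\cF^{-j}=\cL(P(n,j))$. By the index theorem, the $\iota$-th cohomology of this bundle is non-zero for $2j<n^\delta$ and zero for $2j>n^\delta$.

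Apply Theorem \ref{main} with $w=r_0$, so that $\dim R=3w$, and put $l=q+\iota$. Only finitely many $\gamma$ contribute to $H^l_\mm(R/I^n)$, so this module has finite length. Let $J$ be the largest integer below $n^\delta/2$. Every $\gamma$ with $|\gamma|\le J$ contributes, so the length is at least $\binom Jw$. This grows like $n^{\delta w}$, and $\delta w>c\dim R$. For large $n$ the module is also non-zero in degree $an+b-J<-n^c$.
\end{proof}

\begin{Theorem}\label{dioph}
Assume that $K$ has characteristic zero, and let $\Phi\in\ZZ[x_1,\dots,x_h]$ be non-zero, with $h\geq1$. There are a homogeneous ideal $I$ of a polynomial ring $R$ and an integer $l$ such that for all $n\ge1$
$$\dim_KH^l_\mm(R/I^n)=\#\{\alpha\in\NN^h\mid|\alpha|=n,\ \Phi(\alpha)=0\}.$$
\end{Theorem}

\begin{proof}
Let $c>\deg\Phi$, and let $X$ be the Proj of the finitely generated graded subalgebra $K[z_0]+(z_1,\dots,z_h)^c$ of $K[z_0,\dots,z_h]$. The map $\pi:\PP^h\to X$ is finite and bijective, and it is an isomorphism away from $(1:0:\dots:0)$.

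Set $z_0=1$ and $\Lambda=K[z_1,\dots,z_h]/(z_1,\dots,z_h)^c$. For a subspace $W\subseteq\Lambda$, let $\cO_W$ be its preimage under $\pi_*\cO_{\PP^h}\to\Lambda$. Then $\cO_K=\cO_X$, and every $\cO_W$ is a coherent $\cO_X$-module. For a unit $\theta\in\Lambda$, the sheaf $\cO_{K\theta}$ is invertible, and $\cO_W\otimes\cO_{K\theta}\cong\cO_{W\theta}$.

Write $\Phi(\alpha)=\sum_\varepsilon\Phi_\varepsilon\prod_i\binom{\alpha_i}{\varepsilon_i}$, and define the functional $\lambda:\Lambda\to K$ by $\lambda(z^\varepsilon)=\Phi_\varepsilon$. With $(1+z)^\alpha=\prod_i(1+z_i)^{\alpha_i}$ we get $\lambda((1+z)^\alpha)=\Phi(\alpha)$. Put
$$\cG=\cO_{\ker\lambda},\qquad\cL_i=\cO_{K(1+z_i)^{-1}},\qquad\cE=\cL_1\oplus\dots\oplus\cL_h.$$
For $\cL^\alpha=\bigotimes_i\cL_i^{\alpha_i}$ there is an exact sequence
$$0\to\cG\otimes\cL^\alpha\to\pi_*\cO_{\PP^h}\to K\to0,$$
in which a local section $f$ is sent to $\lambda((1+z)^\alpha f)$. On global sections this map is multiplication by $\Phi(\alpha)$. Since $H^1(\PP^h,\cO)=0$, we obtain $H^1(X,\cG\otimes\cL^\alpha)\cong K/\Phi(\alpha)K$.

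Finally, $\Sym^n\cE=\bigoplus_{|\alpha|=n}\cL^\alpha$, so Theorem \ref{main} with $w=0$ gives the claim.
\end{proof}

\begin{Remark}
(i) For $\Phi=x_1+x_2+x_3-x_1x_2$ the formula counts the ordered factorizations of $n$ into two factors greater than $1$. So, for $n\geq2$, the module $H^l_\mm(R/I^n)$ vanishes if and only if $n$ is a prime number.

(ii) For $\Phi=x_1-\tau$ with $\tau\in\ZZ_{>0}$, the module is non-zero only for $n=\tau$. Here $X$ and $\cE$ do not depend on $\tau$, and the sheaves $\cM$ are the fibres of a flat family over the $\tau$-line. We may choose $M$ for the whole family and then specialize $\tau$. The resulting ideals have a bounded number $r$ of variables, a bounded number $s$ of generators and a bounded generating degree $d$. So even when the vanishing of $H^l_\mm(R/I^n)$ stabilizes, the place where it does so has no bound in terms of $r,s,d$.
\end{Remark}

For the last two examples let $K$ have characteristic zero. The nodal cubic $Y\subset\PP^2$ with equation $f=xyz+x^3-y^3$ is parametrized by $a\mapsto(a:a^2:a^3-1)$. For $\tau\ne0$ in an algebraically closed extension of $K$, let $Z_\tau$ be the set of nine points of $Y$ with $a^9=\tau$, and let $\cI_\tau$ be its ideal sheaf. The following fact is classical and goes back to Halphen.

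\begin{Lemma}\label{nine}
If $\tau^j\ne1$ for $1\le j\le n$, then $H^0(\cI_\tau^n(3n))$ is spanned by $f^n$ and $H^1(\cI_\tau^n(3n))=0$. If $\tau$ is a primitive $n$-th root of unity, then $H^0(\cI_\tau^n(3n))$ has dimension two.
\end{Lemma}

\begin{proof}
The forms of degree $3j$ pull back onto the space of polynomials in $a$ of degree at most $9j$ whose coefficient of $a^{9j}$ is $(-1)^j$ times the constant term. Indeed, one inclusion is clear, and both spaces have dimension $9j$. The polynomial $(a^9-\tau)^j$ lies in this space exactly when $\tau^j=1$.

So the line bundle $\cO_Y(3j)(-jZ_\tau)$, whose Euler characteristic is zero, has $h^0=h^1=1$ if $\tau^j=1$, and has no cohomology otherwise. The claim follows by induction from the exact sequences
$$0\to\cI_\tau^{j-1}(3j-3)\xrightarrow{\ f\ }\cI_\tau^j(3j)\to\cO_Y(3j)(-jZ_\tau)\to0.\qedhere$$
\end{proof}

Let $A=K[t,t^{-1}]$, and let $\Gamma\subset\PP^2_A$ be the curve with fibres $Z_\tau$. It is isomorphic to the line $a\neq0$, and it is finite and \'etale over $A$.

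\begin{Example}\label{prime}
Let $R=K[t,x,y,z]$, and let $P$ be the kernel of the map $R\to K[a,b]$ given by
$$t\mapsto a^9,\qquad(x,y,z)\mapsto b\,(a,a^2,a^3-1).$$
Then $P$ is a prime of height two. For every primitive $n$-th root of unity $\zeta$,
$$\nn_\zeta:=(t-\zeta,x,y,z)\in\Ass\Ext^3_R(R/P^n,R).$$
\end{Example}

\begin{proof}
Grade $R$ by the degree in $x,y,z$. Over $t\ne0$, the ideal $P$ defines the cone over $\Gamma$. By Lemma \ref{nine} with $\tau=t$, the part of degree $3n$ of the symbolic power $P^{(n)}$ is $K[t]f^n$.

By the same lemma there is a form $f'\in H^0(\cI_\zeta^n(3n))$ which is not a multiple of $f^n$. Thus $f'\notin P^{(n)}+(t-\zeta)$. As $\Gamma$ is \'etale over $A$, the ideal $P^{(n)}+(t-\zeta)$ defines the sheaf $\cI_\zeta^n$. So a power of $\nn_\zeta$ multiplies $f'$ into this ideal. Since $t-\zeta$ is regular on $R/P^{(n)}$, this ring has depth one at $\nn_\zeta$.

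Consequently $R/P^{(n)}$ has projective dimension three at $\nn_\zeta$. It has projective dimension at most two at all primes of height at most three, because $P$ is its only associated prime. Hence $\nn_\zeta$ is a minimal prime of $\Ext^3_R(R/P^{(n)},R)$. This module embeds in $\Ext^3_R(R/P^n,R)$, since $P^{(n)}/P^n$ has codimension at least three.
\end{proof}

Four is the least possible number of variables. Indeed, let $\dim R\le3$ and write $I=hJ$, where $h$ is a polynomial and $J=R$ or $J$ has height at least two. Then $\Ext^1_R(R/I^n,R)\cong R/(h^n)$ and $\Ext^2_R(R/I^n,R)\cong\Ext^2_R(R/J^n,R)$, and these modules are zero or unmixed of codimension one and two, respectively. So every associated prime of $\Ext^j_R(R/I^n,R)$ has height $j$ and lies in $\Ass(R/I^n)$. Brodmann's theorem then gives finiteness.

\begin{Example}\label{normal}
Let $W$ be the blow-up of $\PP^2_A$ along $\Gamma$. Let $\cL$ be its relative anticanonical bundle, and choose a very ample bundle $\cA$ and an integer $c\ge1$ such that $\cL\otimes\cA^c$ is very ample. Then
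$$D=\bigoplus_{n,k\ge0}H^0\bigl(W\times\PP^2,\ (\cL^n\otimes\cA^{k+cn})\boxtimes\cO(k+cn)\bigr)$$
is a normal domain of finite type over $K$. If $\uu$ is the ideal generated by the part of degree $(n,k)=(0,1)$, then $H^2_\uu(D)$ has infinitely many minimal primes.
\end{Example}

\begin{proof}
The ring $D$ is the section ring of two very ample bundles on a smooth integral scheme which is projective over $A$. So it is a finitely generated normal domain. The line bundles on $\PP^2$ have no first cohomology. Hence the K\"unneth formula gives
$$H^2_\uu(D)\cong\bigoplus_{n,k\ge0}H^1(W,\cL^n\otimes\cA^k)\otimes_KH^0(\PP^2,\cO(k)).$$

On the geometric generic fibre of $W$, the bundle $\cL$ is the class of the strict transform of $Y$. This is an irreducible curve of self-intersection zero, so $\cL$ is nef. On that fibre, $H^1(\cL^n\otimes\cA^k)$ vanishes for $k>0$ by Kodaira's theorem, and for $k=0$ by Lemma \ref{nine}. Thus $H^2_\uu(D)$ is a torsion $A$-module, and every prime in its support lies over a closed point of $\operatorname{Spec}A$.

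Let $\zeta$ be a primitive $n$-th root of unity. By Lemma \ref{nine}, the restriction of $H^0(W,\cL^n)=Af^n$ to the fibre over $\zeta$ is not surjective. So $H^1(W,\cL^n)$ has a non-zero element annihilated by $t-\zeta$. It follows that the support of $H^2_\uu(D)$ has a minimal prime over each root of unity.
\end{proof}

\end{document}
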